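\documentclass{amsart}
\usepackage{amssymb,amscd}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Conv}[Thm]{Convention}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\VC}{\mathcal{VC}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\too}{\longrightarrow}
\newcommand{\stars}{\medbreak\centerline{*\ *\ *}\medbreak}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
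\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Codescent and overgroups]{Codescent and the Farrell-Jones Conjecture\,:\\ Overgroups of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a group $G$ and a subgroup $\Gamma$ of finite index. We prove that if $\Gamma$ satisfies the $K$-theoretic Farrell-Jones Conjecture with coefficients in stable $\infty$-categories, then so does $G$. Consequently, this conjecture is equivalent to its version with finite wreath products. The same holds with coefficients in dg-categories. We treat the conjecture as a codescent statement, show that it forces codescent for every finitary localizing invariant of $\Gamma$-categories, and transport this stronger property from $\Gamma$ to $G$ by tensor induction. Along the way, we find that the whole conjecture follows from the surjectivity of its assembly maps in degree zero.
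\end{abstract}

\maketitle

\section{Introduction}

The Farrell-Jones Conjecture \cite{FJ} predicts that the algebraic $K$-theory of a group ring is assembled from the virtually cyclic subgroups. Once coefficients are allowed, as in Bartels-Reich \cite{BR} and Bunke-Kasprowski-Winges \cite{BKW}, it passes to subgroups, finite products and directed colimits. One basic inheritance property has been missing from this list, and the purpose of this article is to establish it. We first describe the question and the idea of the answer.

Let a group $G$ act on a small idempotent complete stable $\infty$-category $\cat D$. Each subgroup $H$ has an orbit category $\cat D_{hH}$. For instance, if $\cat D$ consists of the perfect modules over a ring $R$, with trivial action, then $\cat D_{hH}$ consists of the perfect $R[H]$-modules. We say that $G$ \emph{satisfies the conjecture} if the assembly map
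\begin{equation}\label{assembly}
\colim_{G/H\in\Or_{\VC}(G)}K(\cat D_{hH})\too K(\cat D_{hG})
\end{equation}
is an equivalence for every $\cat D$. Here $K$ is non-connective $K$-theory and $\Or_{\VC}(G)$ is the category of orbits with virtually cyclic isotropy. The question is this\,:

\smallbreak
\emph{If a subgroup of finite index in $G$ satisfies the conjecture, does $G$ satisfy it\,?}
\smallbreak

For additive coefficients, this is Problem~1.1 of Wang \cite{Wang}. He reduces its $K$-theoretic part to extensions with hyperelementary quotient, and rationally to extensions with cyclic quotient. For lack of an answer, it has become standard to work with the formally stronger conjecture \emph{with finite wreath products}, which asks that $G\wr F$ satisfy the conjecture for all finite groups~$F$; see \cite{BLRR,BKW} and the Full Farrell-Jones Conjecture in \cite{Lueck}. That version has been verified for many classes of groups, each time by returning to their geometry. To our knowledge, no general passage to overgroups was known, even in index two.

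We prove that \emph{the answer is yes} (Theorem~\ref{main-thm}). In particular, \emph{the conjecture is equivalent to the conjecture with finite wreath products} (Corollary~\ref{wreath-cor}). Both statements also hold for $k$-linear coefficients, for any commutative ring spectrum~$k$. For $k=\mathbb Z$, these are the dg-categories.

In the language of Balmer and Matthey \cite{BM}, an Isomorphism Conjecture is a \emph{codescent} statement\,: a diagram should be the derived induction of its restriction to a subcategory. Codescending diagrams are rigid, in that an equivalence on the subcategory is an equivalence everywhere \cite[Cor.~6.3]{BM}, and one studies the property by moving it along suitable functors. We consider diagrams defined on \emph{all} categories with $G$-action, namely to the finitary localizing invariants. Rigidity then has the following analogue, which we call \emph{universal codescent}\,: an invariant that vanishes on the categories induced from virtually cyclic subgroups vanishes everywhere.

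The proof has two steps. First, the conjecture for a group $\Gamma$ implies universal codescent for $\Gamma$ (Theorem~\ref{detect-thm}). Second, the larger domain offers a functor that the orbit category does not have. If $\Gamma$ is normal of index $n$ in $G$, the $n$-th tensor power of a $\Gamma$-category is a $G$-category. This functor is not additive, but its failure to preserve localization sequences is induced from smaller groups. Composing an obstruction to the conjecture for $G$ with it therefore gives an invariant of $\Gamma$-categories (Proposition~\ref{norm-prop}). This invariant has no reason to be the $K$-theory of any coefficient category, which is why the first step is needed.

Both steps have precursors. The first owes its method to Efimov \cite{Ef}. His duality theorem for localizing motives over a rigid monoidal category implies that $K$-theory with coefficients detects equivariant motives, and the directed resolution and the trace-class argument used below are adapted from his work. We give a complete proof of the case we need. It uses only surjectivity on $K_0$, so that \emph{the conjecture holds for $G$ as soon as \eqref{assembly} is surjective on $\pi_0$ for all~$\cat D$}. The second step uses the categorical form of the norm of \cite{HHR}. Its compatibility with motivic equivalences is studied for finite groups by Hilman and Ramzi \cite{Hil,HR}, and related tensor powers appear in the work on Bernoulli shifts \cite{CEKN,KN}. The new point is that the two together solve the overgroup problem.

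The scope of the result should be stated plainly. Our conclusion for $G$ contains the classical conjecture with additive coefficients, but our hypothesis on $\Gamma$ involves stable, or at least dg, coefficients. We do not prove that the additive conjecture for $\Gamma$ alone suffices, and we do not treat $L$-theory.

\medbreak

The paper is organized as follows.

Section~\ref{s-cod} defines invariants and universal codescent. In Section~\ref{s-basic}, we pull this property back along homomorphisms and iterate it.

Section~\ref{s-nuclear} is preparatory. It shows that certain equivariant functors are represented by objects of an orbit category. This is used in Section~\ref{s-detect} to detect universal codescent in~$K_0$. A reader willing to accept Theorem~\ref{detect-thm} may skip both sections.

Tensor induction is the subject of Section~\ref{s-norm}, and the main theorem is proved in Section~\ref{s-over}. Section~\ref{s-class} restates the results as properties of a class of groups, with references to the proofs.

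Appendix~\ref{app} recalls the standard facts on stable categories that we use.

\section{The notion of universal codescent}\label{s-cod}

In this section, we define the diagrams to which codescent will be applied, and we turn codescent into a vanishing statement.

\begin{Conv}
We fix an $\mathbb E_\infty$-ring $k$; the conjecture of the Introduction is the case of the sphere spectrum. We write $\Cat$ for the $\infty$-category of small idempotent complete $k$-linear stable $\infty$-categories and exact $k$-linear functors. Its unit is $\one=\Perf(k)$. Groups are discrete. A \emph{$G$-category} is an object of $\Cat^G=\Fun(BG,\Cat)$, and a \emph{$G$-functor} is a morphism there. A \emph{family} is a non-empty set of subgroups closed under conjugation and under passage to subgroups. All colimits are meant in the $\infty$-categorical sense.
\end{Conv}

\begin{Not}
For a $G$-category $\cat C$ and a $G$-set $S$, let $\cat C[S]\simeq\cat C\otimes\one[S]$ be the coproduct of copies of $\cat C$ indexed by $S$, with the diagonal action. Let $\ind_H^G$ be the left adjoint of the restriction $\res_H^G\colon\Cat^G\to\Cat^H$. We have
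$$
\cat C[G/H]\simeq\ind_H^G\res_H^G\cat C\qquad\text{and}\qquad\cat C[G/H]_{hG}\simeq\cat C_{hH}\,.
$$
\end{Not}

\begin{Def}
A \emph{$G$-invariant} is a functor $E\colon\Cat^G\to\Sp$ which preserves the zero object and filtered colimits, and takes Karoubi sequences (\ref{A-karoubi}) to cofibre sequences.
\end{Def}

Such a functor preserves finite coproducts, since these give split Karoubi sequences. Hence it preserves all coproducts. By~\ref{A-exact}, if $E$ is a $G$-invariant, then so is $E(-\otimes\cat C)$, and $E\circ\ind_H^G$ is an $H$-invariant.

\begin{Def}
Let $\F$ be a family of subgroups of $G$ and let $\Or_\F(G)$ be the category of orbits with isotropy in $\F$. A $G$-invariant $E$ \emph{satisfies $\F$-codescent} if
\begin{equation}\label{alpha}
\colim_{G/H\in\Or_\F(G)}E(\cat C[G/H])\too E(\cat C)
\end{equation}
is an equivalence for every $\cat C$. The pair $(G,\F)$ has \emph{universal codescent} if every $G$-invariant satisfies $\F$-codescent.
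\end{Def}

The source of \eqref{alpha} is the value at $G/G$ of the derived induction, from $\Or_\F(G)$, of the diagram $G/H\mapsto E(\cat C[G/H])$. So we are asking for codescent of this diagram at $G/G$, in the sense of \cite[Def.~4.3]{BM}.

\begin{Ex}\label{K-ex}
By~\ref{A-exact}, the functor $K_G(\cat C):=K(\cat C_{hG})$ is a $G$-invariant. For the family $\VC$ of virtually cyclic subgroups, \eqref{alpha} becomes \eqref{assembly}. We say that $G$ \emph{satisfies $\FJ_k$} if $K_G$ satisfies $\VC$-codescent. This is the Farrell-Jones Conjecture with $k$-linear coefficients.
\end{Ex}

\stars

\begin{Def}
A $G$-invariant $E$ is \emph{$\F$-null} if $E(\cat C[S])=0$ for all $G$-categories $\cat C$ and all $G$-sets $S$ with isotropy in $\F$.
\end{Def}

\begin{Lem}\label{null-lem}
A $G$-invariant $E$ is $\F$-null if and only if $E\circ\ind_H^G=0$ for all $H\in\F$.
\end{Lem}

\begin{proof}
The condition is sufficient because $E$ preserves coproducts. Conversely, an $H$-category $\cat X$ is a direct summand of $\res_H^G\ind_H^G\cat X$. Hence $\ind_H^G\cat X$ is a direct summand of $(\ind_H^G\cat X)[G/H]$.
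\end{proof}

\begin{Prop}[Rigidity of invariants]\label{rigid-prop}
For a pair $(G,\F)$, the following are equivalent\,:
\begin{itemize}
\item[(i)] $(G,\F)$ has universal codescent;
\item[(ii)] every $\F$-null $G$-invariant is zero;
\item[(iii)] every $\F$-null $G$-invariant vanishes at $\one$.
\end{itemize}
\end{Prop}

\begin{proof}
If $E$ is $\F$-null, the source of \eqref{alpha} is zero. So (i) implies (ii), which implies (iii). If $E$ is $\F$-null, so is $E(-\otimes\cat C)$. So (iii) implies (ii).

Assume (ii). Let $E$ be any $G$-invariant and let $E'(\cat C)$ be the cofibre of \eqref{alpha}. Then $E'$ is a $G$-invariant, being a colimit of such, and it suffices to see that it is $\F$-null. Fix $\cat C$. The functor $G/H\mapsto E(\cat C[G/H])$ extends to a colimit-preserving functor $T$ on the $\infty$-category of $G$-spaces, that is, of presheaves on the category of all orbits. Since $E$ preserves coproducts, $T(S)\simeq E(\cat C[S])$ naturally in the $G$-set $S$. The colimit in $G$-spaces of the objects of $\Or_\F(G)$ is the classifying space $E_\F G$. Thus the map \eqref{alpha} for $\cat C[S]$ is $T(S\times E_\F G)\to T(S)$. If $S$ has isotropy in $\F$, then $S\times E_\F G\to S$ is an equivalence of $G$-spaces, and so $E'(\cat C[S])=0$.
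\end{proof}

From now on, we use Proposition~\ref{rigid-prop} without comment.

\section{Basic properties of universal codescent}\label{s-basic}

We record two formal properties. The second is the counterpart of \cite[Prop.~13.7]{BM} and of the usual transitivity principle.

\begin{Prop}[Pulling back]\label{pull-prop}
Let $\pi\colon G'\to G$ be a homomorphism and put $\pi^*\F=\{H\le G'\mid\pi(H)\in\F\}$. If $(G,\F)$ has universal codescent, so does $(G',\pi^*\F)$.
\end{Prop}

\begin{proof}
Let $E$ be a $\pi^*\F$-null $G'$-invariant, and let $\pi^*\colon\Cat^G\to\Cat^{G'}$ be restriction along $\pi$. A $G$-set with isotropy in $\F$ restricts to a $G'$-set with isotropy in $\pi^*\F$. So $E\circ\pi^*$ is an $\F$-null $G$-invariant, and $E(\one)=E(\pi^*\one)=0$.
\end{proof}

For $H\le G$, we write $\F|_H$ for the family of those members of $\F$ which lie in $H$.

\begin{Prop}[Iterating]\label{iter-prop}
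Let $\F$ and $\cat G$ be families of subgroups of $G$. Assume that $(G,\cat G)$ has universal codescent, and that so does $(H,\F|_H)$ for all $H\in\cat G$. Then $(G,\F)$ has universal codescent.
\end{Prop}

\begin{proof}
Let $E$ be $\F$-null. For $H\in\cat G$, the $H$-invariant $E\circ\ind_H^G$ is $\F|_H$-null by Lemma~\ref{null-lem} and the transitivity of induction. Hence it is zero. By the same lemma, $E$ is $\cat G$-null, and therefore zero.
\end{proof}

\section{Nuclear functors}\label{s-nuclear}

We fix a group $G$. Our aim is a criterion for a $G$-functor to come from an object of an orbit category $\cat D_{hG}$. Such an object has a class in $K_0(\cat D_{hG})$, to which the conjecture can be applied.

We write $\Fun_G(\cat C,\cat Q)\in\Cat$ for the category of $G$-functors. The $G$-category $\one[G]$ is generated by objects $e_g$, for $g\in G$, and evaluation at $e_1$ is an equivalence $\Fun_G(\one[G],\cat Q)\simeq\cat Q$. We denote by $\hat y\colon\one[G]\to\cat Q$ the $G$-functor corresponding to $y\in\cat Q$, so that $\hat y(e_g)=gy$. Right translation gives $G$-functors $\rho_g\colon\one[G]\to\one[G]$ with $\rho_g(e_h)=e_{hg}$.

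\begin{Def}
The \emph{finite} $G$-categories are the objects of the smallest full subcategory of $\Cat^G$ which contains $\one[G]$ and is closed under finite colimits.
\end{Def}

\begin{Lem}\label{finite-lem}
\begin{itemize}
\item[(i)] Finite $G$-categories are compact in $\Cat^G$, and every $G$-category is a filtered colimit of finite ones.
\item[(ii)] If $\cat C$ is finite, every $G$-functor $\varphi\colon\cat C\to\cat Q$ is a compact object of the category $\Fun_G(\cat C,\Ind\cat Q)$ of $G$-functors to $\Ind\cat Q$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) The object $\one[G]$ corepresents the functor sending $\cat Q$ to its space of objects. This functor preserves filtered colimits. It is also conservative. Indeed, the space of maps from $x$ to $y$ is naturally a retract of the space of automorphisms of $x\oplus y$, by means of triangular matrices. So an exact functor which is an equivalence on spaces of objects is fully faithful, hence an equivalence. Thus $\one[G]$ is a compact generator, and the claim follows from \cite[Prop.~5.3.5.11]{HTT}.

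(ii) This is clear for $\cat C=0$, and for $\cat C=\one[G]$, where the category in question is $\Ind\cat Q$. The construction $\Fun_G(-,\Ind\cat Q)$ turns a pushout into a pullback along colimit-preserving functors. An object of such a pullback is compact when its three components are.
\end{proof}

\begin{Not}
For a $G$-category $\cat C$, put $\cat C^\vee:=\Fun_G(\cat C,\one[G])$. This is a $G$-category through right translation, with $g\varphi=\rho_g^{-1}\varphi$. The evaluation $\cat C^\vee\otimes\cat C\to\one[G]$ is equivariant for two copies of $G$. The first acts on $\cat C$ and by left translation, the second on $\cat C^\vee$ and by right translation. Let the second copy act on a further $G$-category $\cat Q$. Tensoring with $\cat Q$ and taking orbits for that copy gives a $G$-functor
\begin{equation}\label{eval}
(\cat C^\vee\otimes\cat Q)_{hG}\otimes\cat C\too(\one[G]\otimes\cat Q)_{hG}\simeq\cat Q\,,
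\end{equation}
natural in $\cat Q$. Its adjoint is a functor
$$
\theta\colon(\cat C^\vee\otimes\cat Q)_{hG}\too\Fun_G(\cat C,\cat Q)\,,
$$
which sends the image $[\varphi\otimes y]$ of $\varphi\otimes y$ to the composite $\hat y\varphi$.
\end{Not}

\begin{Def}
A $G$-functor $\cat C\to\cat Q$ is \emph{nuclear} if it lies in the essential image of~$\theta$.
\end{Def}

\begin{Lem}\label{theta-lem}
If $\cat C$ is finite, then $\theta$ is fully faithful. In particular, the nuclear functors form a thick subcategory of $\Fun_G(\cat C,\cat Q)$, which contains every $G$-functor that factors through $\one[G]$.
\end{Lem}

\begin{proof}
The objects $[\varphi\otimes y]$ generate the source of $\theta$ as a thick subcategory, so it suffices to compare mapping spectra between them. By~\ref{A-cat} and~\ref{A-orbits},
$$
\hom([\varphi\otimes y],[\psi\otimes z])\simeq\bigoplus_{g\in G}\hom(\varphi,\rho_g\psi)\otimes_k\hom(gy,z)\,.
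$$
Here $\hom(gy,z)\simeq\hom(\hat y\rho_g,\hat z)$. On the summand $g$, the functor $\theta$ sends $a\otimes b$ to the composite $\hat y\varphi\to\hat y\rho_g\psi\to\hat z\psi$ of the maps induced by $a$ and $b$.

Let $R\colon\Ind\cat Q\to\Ind\one[G]$ be the right adjoint of the extension of $\hat y$. It is $k$-linear and equivariant. By adjunction, there is a map
$$
\bigoplus_{g\in G}\hom(\hat y\rho_g,\hat z)\otimes_k\rho_g\too R\hat z
$$
of $G$-functors from $\one[G]$ to $\Ind\one[G]$. It is an equivalence at $e_1$, because the component of $R(z)$ at $e_g$ is $\hom(gy,z)$. Hence it is an equivalence. By Lemma~\ref{finite-lem}\,(ii), the functor $\hom(\varphi,-)$ preserves colimits, so it commutes with sums and with tensoring by $k$-modules. We obtain
$$
\bigoplus_{g\in G}\hom(\varphi,\rho_g\psi)\otimes_k\hom(\hat y\rho_g,\hat z)\ \xrightarrow{\ \sim\ }\ \hom(\varphi,R\hat z\psi)\simeq\hom(\hat y\varphi,\hat z\psi)\,,
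$$
and this is the map described above. The image of $\theta$ is then thick, since its source is stable and idempotent complete. It contains all the composites $\hat y\varphi$.
\end{proof}

\begin{Prop}[Nuclearity passes to kernels]\label{kernel-prop}
Let $\cat B\xrightarrow{i}\cat A\xrightarrow{p}\cat Q$ be a Karoubi sequence of $G$-categories, and let $f\colon\cat C\to\cat B$ be a $G$-functor with $\cat C$ finite. If $if$ is nuclear, so is $f$.
\end{Prop}

\begin{proof}
By~\ref{A-exact}, we have a Karoubi sequence
$$
(\cat C^\vee\otimes\cat B)_{hG}\too(\cat C^\vee\otimes\cat A)_{hG}\too(\cat C^\vee\otimes\cat Q)_{hG}\,.
$$
Choose $w'$ in the middle term with $\theta(w')\simeq if$. Its image $w''$ on the right satisfies $\theta(w'')\simeq pif\simeq0$, so $w''\simeq0$ by Lemma~\ref{theta-lem}. Thus $w'$ comes from an object $w$ on the left, and $i\,\theta(w)\simeq if$. As $i$ is fully faithful, $\theta(w)\simeq f$.
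\end{proof}

\section{Detecting codescent in $K_0$}\label{s-detect}

We now show that the single invariant $K_G$ controls all the others. The unit $\one$ is first written as a quotient of a category built from copies of $\one[G]$.

\begin{Prop}[Resolving the unit]\label{resol-prop}
There is a Karoubi sequence of $G$-categories $\cat B\to\cat A\to\one$ with the following properties\,:
\begin{itemize}
\item[(a)] every $G$-invariant which vanishes at $\one[G]$ vanishes at $\cat A$;
\item[(b)] every $G$-functor from a finite $G$-category to $\cat B$ is nuclear.
\end{itemize}
\end{Prop}

\begin{proof}
Order $P=G\times\mathbb N$ by declaring $(g,m)<(g',m')$ whenever $m<m'$. We call $m$ the \emph{level} of $(g,m)$. The group $G$ acts on $P$ by left translation. Let $\cat A$ be the $G$-category of compact objects in $\Fun(P^{\mathrm{op}},\Mod_k)$. It is generated by the representable objects $h_x$, and $\hom(h_x,h_y)$ is $k$ if $x\le y$ and zero otherwise.

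The colimit functor $\Fun(P^{\mathrm{op}},\Mod_k)\to\Mod_k$ sends each $h_x$ to $k$. It restricts to a $G$-functor $\cat A\to\one$. Consider the cofibres of the maps $h_x\to h_y$, for $x\le y$. A diagram is right orthogonal to all of them exactly when it inverts all arrows of $P$. Since $P$ is directed, it is weakly contractible, so the constant diagram functor identifies $\Mod_k$ with the category of such diagrams. The colimit functor is therefore a Bousfield localization whose kernel is generated by compact objects. By~\ref{A-karoubi}, we get a Karoubi sequence $\cat B\to\cat A\to\one$.

Let $\cat A_m\subset\cat A$ be the thick subcategory generated by the $h_x$ of level at most $m$, with $\cat A_{-1}=0$. Let $\cat L_m\subset\cat A_m$ be generated by those of level exactly $m$. Both are $G$-stable. Distinct elements of the same level are incomparable, so $\cat L_m\simeq\one[G]$. Moreover, $\hom(\cat L_m,\cat A_{m-1})=0$. Hence the right adjoint of $\Ind\cat L_m\to\Ind\cat A_m$ fixes the generators of level $m$ and kills the others. It restricts to a $G$-functor $r\colon\cat A_m\to\cat L_m$. The cofibre of the counit takes values in $\cat A_{m-1}$, as one sees on generators, and defines a $G$-functor $l\colon\cat A_m\to\cat A_{m-1}$. Omitting the inclusions, we obtain a Karoubi sequence and a cofibre sequence of $G$-functors\,:
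$$
\cat L_m\too\cat A_m\xrightarrow{\ l\ }\cat A_{m-1}\qquad\text{and}\qquad r\too\id_{\cat A_m}\too l\,.
$$
The first gives (a), by induction on $m$ and because $\cat A=\colim_m\cat A_m$.

For (b), let $\cat C$ be finite. By Proposition~\ref{kernel-prop}, it suffices to show that every $G$-functor $f\colon\cat C\to\cat A$ is nuclear. Since $\cat C$ is compact, $f$ takes values in some $\cat A_m$. It is then an extension of $lf$ by $rf$. The functor $rf$ factors through $\one[G]$, and $lf$ is nuclear by induction on $m$. We conclude by Lemma~\ref{theta-lem}.
\end{proof}

\begin{Thm}[Detection in $K_0$]\label{detect-thm}
For a group $G$ and a family $\F$, the following are equivalent\,:
\begin{itemize}
\item[(i)] $(G,\F)$ has universal codescent;
\item[(ii)] $K_G$ satisfies $\F$-codescent;
\item[(iii)] for every $G$-category $\cat D$, the assembly map
$$
\pi_0\Big(\colim_{G/H\in\Or_\F(G)}K(\cat D_{hH})\Big)\too K_0(\cat D_{hG})
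$$
is surjective.
\end{itemize}
\end{Thm}

\begin{proof}
Only (iii)$\Rightarrow$(i) needs a proof. Let $E$ be an $\F$-null $G$-invariant, and take the sequence $\cat B\to\cat A\to\one$ of Proposition~\ref{resol-prop}. The trivial subgroup belongs to $\F$, so $E(\cat A)=0$. To get $E(\one)=0$, it remains to show that $E(\cat B)=0$. By Lemma~\ref{finite-lem}\,(i), every element of $\pi_*E(\cat B)$ has the form $E(f)(\xi)$, for a $G$-functor $f\colon\cat C\to\cat B$ with $\cat C$ finite and an element $\xi\in\pi_*E(\cat C)$.

Put $\cat D:=\cat C^\vee\otimes\cat B$. Since $f$ is nuclear, $f\simeq\theta(w)$ for some $w\in\cat D_{hG}$. For a $G$-set $S$, we have $\cat D[S]\simeq\cat C^\vee\otimes\cat B[S]$. Combining the action~\ref{A-action} of $K$-theory with \eqref{eval} for $\cat Q=\cat B[S]$ gives maps
$$
K(\cat D[S]_{hG})\otimes E(\cat C)\too E(\cat D[S]_{hG}\otimes\cat C)\too E(\cat B[S])\,,
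$$
natural in $S$. Taking the colimit over $\Or_\F(G)$, we get a commutative square
$$
\begin{CD}
\big(\colim_{G/H}K(\cat D_{hH})\big)\otimes E(\cat C)@>>>\colim_{G/H}E(\cat B[G/H])\\
@VVV@VVV\\
K(\cat D_{hG})\otimes E(\cat C)@>>>E(\cat B)\,.
\end{CD}
$$
The bottom map sends $[w]\otimes\xi$ to $E(f)(\xi)$. By (iii), the class $[w]\otimes\xi$ lifts to the upper left corner. The upper right corner is zero because $E$ is $\F$-null. Hence $E(f)(\xi)=0$.
\end{proof}

\section{Tensor induction}\label{s-norm}

For this section, we fix a normal subgroup $\Gamma$ of finite index $n$ in a group $G$, and we put $I=G/\Gamma$. We study a non-additive functor from $\Gamma$-categories to $G$-categories.

Choose coset representatives $(g_i)_{i\in I}$, one of which is $1$. They determine a homomorphism
\begin{equation}\label{wreath-hom}
G\too\Gamma^I\rtimes\Sigma_I
\end{equation}
which lifts the action of $G$ on $I$ and sends $\gamma\in\Gamma$ to $(g_i^{-1}\gamma g_i)_{i\in I}$. If $\Gamma$ acts on an object $X$ of a symmetric monoidal $\infty$-category, then $\Gamma^I\rtimes\Sigma_I$ acts on $X^{\otimes I}$.

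\begin{Def}
The \emph{tensor induction} $N\colon\Cat^\Gamma\to\Cat^G$ sends $\cat C$ to $\cat C^{\otimes I}$, with $G$ acting through \eqref{wreath-hom}.
\end{Def}

The functor $N$ is symmetric monoidal and $N(0)=0$. It preserves filtered colimits, because the tensor product does so in each variable. Since $S\mapsto\one[S]$ is symmetric monoidal, we have
\begin{equation}\label{norm-sets}
N(\cat C[S])\simeq(N\cat C)[S^I]
\end{equation}
for every $\Gamma$-set $S$, where $G$ acts on $S^I$ through \eqref{wreath-hom}.

\begin{Lem}\label{filt-lem}
Let $\cat A\to\cat B\to\cat Q$ be a Karoubi sequence of $\Gamma$-categories. There are $G$-stable thick subcategories
$$
N\cat A=\cat T_n\subset\cat T_{n-1}\subset\dots\subset\cat T_1\subset\cat T_0=N\cat B
$$
with the following properties\,:
\begin{itemize}
\item[(i)] $\cat T_1\to N\cat B\to N\cat Q$ is a Karoubi sequence;
\item[(ii)] for $0<j<n$, the Karoubi quotient of $\cat T_j$ by $\cat T_{j+1}$ is a finite sum of $G$-categories induced from subgroups $G'$ with $\Gamma\le G'\ne G$.
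\end{itemize}
\end{Lem}

\begin{proof}
For $J\subset I$, consider $\cat B_J:=\cat A^{\otimes J}\otimes\cat B^{\otimes(I\smallsetminus J)}$. It is a thick subcategory of $N\cat B$ by~\ref{A-exact}. Let $\cat T_j$ be the thick subcategory generated by the $\cat B_J$ with $|J|\ge j$. We have $g\cat B_J=\cat B_{gJ}$, so $\cat T_j$ is $G$-stable.

By~\ref{A-karoubi}, there is a cofibre sequence $e\to\id\to\ell$ of colimit-preserving $k$-linear endofunctors of $\Ind\cat B$. Here $e$ is the colocalization onto $\Ind\cat A$, and $\ell$ is the localization onto its right orthogonal, which is equivalent to $\Ind\cat Q$. Applying them in the $i$-th factor gives commuting endofunctors $e_i$ and $\ell_i$ of $\Ind N\cat B\simeq(\Ind\cat B)^{\otimes I}$. Adjunctions between colimit-preserving $k$-linear functors survive tensoring, so $e_i$ and $\ell_i$ are again a colocalization and its complementary localization. In particular, $\hom(e_iX,\ell_iY)=0$ for all $X$ and $Y$. The category $\Ind\cat B_J$ is the image of the composite of the $e_i$ with $i\in J$. Let $\ell^J$ be the composite of the $\ell_i$ with $i\notin J$.

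Let $|J|=j<n$ and $Y\in\Ind\cat B_J$. We make two observations.
\begin{itemize}
\item[(1)] The fibre of $Y\to\ell^JY$ lies in $\Ind\cat T_{j+1}$. Indeed, this map is a composite of maps $Z\to\ell_iZ$ with $i\notin J$ and $Z\in\Ind\cat B_J$, and the fibre $e_iZ$ of such a map lies in $\Ind\cat B_{J\cup\{i\}}$.
\item[(2)] The object $\ell^JY$ is right orthogonal to $\cat B_{J'}$ whenever $J'\not\subset J$. To see this, use any $i\in J'\smallsetminus J$.
\end{itemize}
Observation (2) applies to every $J'$ with $|J'|>j$. Together with (1), it shows that $\ell^JY$ is the localization of $Y$ away from $\cat T_{j+1}$.

For $J=\varnothing$, this says that the localization of $\Ind N\cat B$ away from $\cat T_1$ is $\ell^{\otimes I}$. The latter is the localization $\Ind N\cat B\to\Ind N\cat Q$, which proves (i).

Now let $0<j<n$. Let $\cat R$ be the Karoubi quotient of $\cat T_j$ by $\cat T_{j+1}$. It is generated by the thick subcategories $\cat R_J$ generated by the images of the $\cat B_J$ with $|J|=j$. If $J'\ne J$ both have $j$ elements, then for $X\in\cat B_{J'}$ and $Y\in\cat B_J$ we get from (2) that
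$$
\hom_{\cat R}(X,Y)\simeq\hom(X,\ell^JY)=0\,.
$$
So $\cat R=\bigoplus_{|J|=j}\cat R_J$, and $G$ permutes the summands as it permutes the sets $J$. Thus $\cat R$ is the sum of the $\ind_{G_J}^G\cat R_J$, where $J$ runs through representatives of the orbits and $G_J$ is the stabilizer of $J$. The group $G_J$ contains $\Gamma$, which acts trivially on $I$. It differs from $G$, because $G$ is transitive on $I$ and $\varnothing\ne J\ne I$.
\end{proof}

\begin{Prop}[Composing with tensor induction]\label{norm-prop}
Let $E$ be a $G$-invariant such that $E\circ\ind_{G'}^G=0$ whenever $\Gamma\le G'\ne G$. Then $E\circ N$ is a $\Gamma$-invariant.
\end{Prop}

\begin{proof}
The composite preserves the zero object and filtered colimits. Given a Karoubi sequence $\cat A\to\cat B\to\cat Q$, Lemma~\ref{filt-lem}\,(ii) shows that $E(N\cat A)\to E(\cat T_1)$ is an equivalence. By Lemma~\ref{filt-lem}\,(i), the sequence $E(N\cat A)\to E(N\cat B)\to E(N\cat Q)$ is then a cofibre sequence.
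\end{proof}

\section{Passing to overgroups}\label{s-over}

We can now move universal codescent upwards. We do so for general families before returning to the virtually cyclic one.

\begin{Thm}[Overgroup property for universal codescent]\label{over-thm}
Let $\Gamma$ be a normal subgroup of finite index in $G$. Let $\F$ be a family of subgroups of $\Gamma$ which is stable under conjugation by $G$, and put
$$
\F':=\{H\le G\mid H\cap\Gamma\in\F\}\,.
$$
If $(\Gamma,\F)$ has universal codescent, so does $(G,\F')$.
\end{Thm}

\begin{proof}
We argue by induction on the index, the case $G=\Gamma$ being the hypothesis. Let $E$ be an $\F'$-null $G$-invariant. If $\Gamma\le G'\ne G$, then $E\circ\ind_{G'}^G$ is $\F'|_{G'}$-null by Lemma~\ref{null-lem}, and hence zero by the induction hypothesis. So $E\circ N$ is a $\Gamma$-invariant, by Proposition~\ref{norm-prop}.

We claim that $E\circ N$ is $\F$-null. Let $S$ be a $\Gamma$-set with isotropy in $\F$, and let $H\le G$ be the stabilizer of a point of $S^I$. The coordinate whose coset representative is $1$ defines a $\Gamma$-equivariant map $S^I\to S$. So $H\cap\Gamma$ fixes a point of $S$, and $H\in\F'$. By \eqref{norm-sets}, we get $E(N(\cat C[S]))=0$ for every $\cat C$, as claimed.

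Since $(\Gamma,\F)$ has universal codescent, $E\circ N=0$. Therefore $E(\one)\simeq E(N\one)=0$.
\end{proof}

\begin{Thm}[Finite index invariance]\label{main-thm}
Let $\Gamma$ be a subgroup of finite index in a group $G$. Then $G$ satisfies $\FJ_k$ if and only if $\Gamma$ does.
\end{Thm}

\begin{proof}
By Theorem~\ref{detect-thm}, a group satisfies $\FJ_k$ exactly when it has universal codescent for its virtually cyclic subgroups. By Proposition~\ref{pull-prop}, this passes to all subgroups. It remains to go from $\Gamma$ to $G$. Replacing $\Gamma$ by the intersection of its conjugates, we may assume that it is normal. A subgroup $H\le G$ is virtually cyclic if and only if $H\cap\Gamma$ is. So Theorem~\ref{over-thm} gives universal codescent for $(G,\VC)$.
\end{proof}

\stars

\begin{Cor}[Extensions]\label{ext-cor}
Let $\pi\colon G\to Q$ be a homomorphism. Assume that $Q$ satisfies $\FJ_k$, and that so does $\pi^{-1}(C)$ for every trivial or infinite cyclic subgroup $C\le Q$. Then $G$ satisfies $\FJ_k$.
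\end{Cor}

\begin{proof}
Every virtually cyclic $V\le Q$ contains such a subgroup $C$ with finite index. So $\pi^{-1}(V)$ satisfies $\FJ_k$ by Theorem~\ref{main-thm}, and so do its subgroups. Now apply Propositions~\ref{pull-prop} and~\ref{iter-prop}, with $\cat G=\pi^*\VC$ and $\F=\VC$.
\end{proof}

\begin{Cor}[Finite wreath products]\label{wreath-cor}
If $G$ satisfies $\FJ_k$, then so does $G\wr F=G^F\rtimes F$ for every finite group $F$.
\end{Cor}

\begin{proof}
By Theorem~\ref{main-thm}, it suffices to know that $\FJ_k$ passes to finite products. This is standard, and we recall the argument. The group $\mathbb Z^2$ satisfies the conjecture for all stable coefficients by \cite{BKW}, hence it satisfies $\FJ_k$. Let $G_1$ and $G_2$ satisfy $\FJ_k$. Corollary~\ref{ext-cor}, applied to the projection $G_1\times\mathbb Z\to G_1$, shows that $G_1\times\mathbb Z$ satisfies $\FJ_k$. Applied to $G_1\times G_2\to G_2$, it then shows that $G_1\times G_2$ does.
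\end{proof}

\begin{Rem}\label{local-rem}
Let $\Lambda$ be a subring of $\mathbb Q$. Theorems~\ref{detect-thm}, \ref{over-thm} and~\ref{main-thm} remain true if assembly maps are tensored with $\Lambda$ and one considers only invariants whose homotopy groups are $\Lambda$-modules. All our constructions preserve this class of invariants. The only change is at the end of the proof of Theorem~\ref{detect-thm}, where one lifts $m[w]$ for some integer $m$ invertible in $\Lambda$. In particular, the rational conjecture also passes to overgroups of finite index.
\end{Rem}

\begin{Rem}
Additive coefficients give $\mathbb Z$-linear ones by passing to bounded complexes and completing idempotents. Hence, if a subgroup of finite index satisfies $\FJ_{\mathbb Z}$, then $G$ satisfies the $K$-theoretic conjecture with additive coefficients of \cite{BR}. We cannot weaken the hypothesis to additive coefficients, because the category $\cat C^\vee\otimes\cat B$ in the proof of Theorem~\ref{detect-thm} has no reason to come from an additive one.
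\end{Rem}

\section{The Farrell-Jones class}\label{s-class}

We gather the results in one statement. Let $\mathfrak F_k$ be the class of groups satisfying $\FJ_k$, as defined in Example~\ref{K-ex}. No wreath products enter this definition.

\begin{Prop}
The following properties hold\,:
\begin{itemize}
\item[(i)] Membership in $\mathfrak F_k$ depends only on the abstract commensurability class of a group.
\item[(ii)] The class $\mathfrak F_k$ coincides with the class of groups satisfying $\FJ_k$ with finite wreath products.
\item[(iii)] An extension of a group in $\mathfrak F_k$ lies in $\mathfrak F_k$ as soon as the kernel and the preimages of the infinite cyclic subgroups do.
\item[(iv)] A group lies in $\mathfrak F_k$ as soon as, for some subgroup of finite index, the assembly map \eqref{assembly} is surjective on $\pi_0$ for all $k$-linear coefficients.
\item[(v)] For $G\in\mathfrak F_k$, the map \eqref{assembly} remains an equivalence when $K$ is replaced by any localizing invariant $\Cat\to\Sp$ that preserves filtered colimits.
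\end{itemize}
\end{Prop}

\begin{proof}
Part (i) is \emph{finite index invariance}~\ref{main-thm}. Parts (ii) and (iii) are Corollaries~\ref{wreath-cor} and~\ref{ext-cor}. Part (iv) combines \emph{detection in $K_0$}~\ref{detect-thm} with (i). Part (v) is also Theorem~\ref{detect-thm}, since such an invariant composed with $(-)_{hG}$ is a $G$-invariant by~\ref{A-exact}.
\end{proof}

\appendix

\section{Recollection on stable categories}\label{app}

The general references are \cite{HA} and \cite{BGT}. The $k$-linear statements follow from the absolute ones, because $\Cat$ is the category of modules over $\Perf(k)$, all of whose objects are dualizable. In particular, colimit-preserving right adjoints of $k$-linear functors between Ind-completions are $k$-linear.

\subsection{Tensor products}\label{A-cat}
The $\infty$-category $\Cat$ is presentable and closed symmetric monoidal. Its finite coproducts are products, and its filtered colimits are computed on underlying $\infty$-categories. Ind-completion, with values in presentable $k$-linear $\infty$-categories, is symmetric monoidal and preserves colimits. The objects $x\otimes y$ generate $\cat X\otimes\cat Y$ as a thick subcategory, and the mapping $k$-modules satisfy
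$$
\hom(x\otimes y,x'\otimes y')\simeq\hom(x,x')\otimes_k\hom(y,y')\,.
$$

\subsection{Karoubi sequences}\label{A-karoubi}
A \emph{Karoubi sequence} is a cofibre sequence $\cat A\to\cat B\to\cat Q$ in $\Cat$ whose first functor is fully faithful. Then $\cat Q$, the \emph{Karoubi quotient}, is the idempotent completion of the Verdier quotient, and $\cat A$ is the kernel of $\cat B\to\cat Q$. The functor $\Ind\cat B\to\Ind\cat Q$ is a Bousfield localization with kernel $\Ind\cat A$, and its right adjoint preserves colimits. Conversely, a Bousfield localization of $\Ind\cat B$ whose kernel is generated by objects of $\cat B$ gives a Karoubi sequence on compact objects; see \cite[Thm.~2.1]{Nee} and \cite[\S\,5]{BGT}. A sequence of $G$-categories is a Karoubi sequence if the underlying sequence is one.

\subsection{Orbits}\label{A-orbits}
For a $G$-category $\cat X$, the colimit $\cat X_{hG}$ over $BG$ satisfies $\Ind(\cat X_{hG})\simeq(\Ind\cat X)^{hG}$. The canonical functor $x\mapsto[x]$ from $\cat X$ is the restriction of the left adjoint of the forgetful functor. Hence the objects $[x]$ generate $\cat X_{hG}$ as a thick subcategory, and
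$$
\hom([x],[y])\simeq\bigoplus_{g\in G}\hom(x,gy)\,.
$$

\subsection{Exactness}\label{A-exact}
The functors $-\otimes\cat C$, $(-)_{hG}$ and $\ind_H^G$ preserve colimits. They also preserve fully faithful functors. For the first two, this follows from the formulas above. For the third, it holds because $\ind_H^G\cat X$ is non-equivariantly a sum of copies of $\cat X$. Hence all three preserve Karoubi sequences.

\subsection{The action of $K$-theory}\label{A-action}
Let $E$ be a $G$-invariant and $\cat C$ a $G$-category. There is a map
$$
K(\cat X)\otimes E(\cat C)\too E(\cat X\otimes\cat C)\,,
$$
natural in $\cat X\in\Cat$ (with trivial action), under which the class of an object $x$ acts as $E(x\otimes-)$.

Indeed, the functor $\cat X\mapsto E(\cat X\otimes_{\mathbb S}\cat C)$ is a localizing invariant of small stable $\infty$-categories which preserves filtered colimits. By \cite[Thm.~8.7]{BGT}, it factors as the universal such invariant $U$ followed by an exact functor. By \cite[Thm.~9.8]{BGT}, there is a natural equivalence $K(\cat X)\simeq\hom(U(\Perf\mathbb S),U(\cat X))$, under which the class of $x$ corresponds to the functor that picks out $x$. Applying the exact functor to this mapping spectrum gives $K(\cat X)\to\hom(E(\cat C),E(\cat X\otimes_{\mathbb S}\cat C))$. For $k$-linear $\cat X$, one composes with the map induced by $\cat X\otimes_{\mathbb S}\cat C\to\cat X\otimes\cat C$.

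\begin{thebibliography}{00}

\bibitem{BM}
P.~Balmer and M.~Matthey, Codescent theory~I\,: Foundations, \emph{Topology Appl.} \textbf{145} (2004), 11--59. Numbering refers to the preprint of 2003.

\bibitem{BLRR}
A.~Bartels, W.~L\"uck, H.~Reich and H.~R\"uping, $K$- and $L$-theory of group rings over $GL_n(\mathbb Z)$, \emph{Publ. Math. IH\'ES} \textbf{119} (2014), 97--125.

\bibitem{BR}
A.~Bartels and H.~Reich, Coefficients for the Farrell-Jones Conjecture, \emph{Adv. Math.} \textbf{209} (2007), 337--362.

\bibitem{BGT}
A.~Blumberg, D.~Gepner and G.~Tabuada, A universal characterization of higher algebraic $K$-theory, \emph{Geom. Topol.} \textbf{17} (2013), 733--838.

\bibitem{BKW}
U.~Bunke, D.~Kasprowski and C.~Winges, On the Farrell-Jones conjecture for localising invariants, arXiv:2111.02490.

\bibitem{CEKN}
S.~Chakraborty, S.~Echterhoff, J.~Kranz and S.~Nishikawa, $K$-theory of noncommutative Bernoulli shifts, \emph{Math. Ann.} \textbf{388} (2024).

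\bibitem{Ef}
A.\,I.~Efimov, Rigidity of the category of localizing motives, \emph{Preprint}, 2025.

\bibitem{FJ}
F.\,T.~Farrell and L.\,E.~Jones, Isomorphism conjectures in algebraic $K$-theory, \emph{J. Amer. Math. Soc.} \textbf{6} (1993), 249--297.

\bibitem{HHR}
M.\,A.~Hill, M.\,J.~Hopkins and D.\,C.~Ravenel, On the nonexistence of elements of Kervaire invariant one, \emph{Ann. of Math.} \textbf{184} (2016), 1--262.

\bibitem{Hil}
K.~Hilman, Parametrised noncommutative motives and equivariant cubical descent in algebraic $K$-theory, \emph{Preprint}, 2022.

\bibitem{HR}
K.~Hilman and M.~Ramzi, Equivariant localizing motives and multiplicative norms on algebraic $K$-theory, \emph{Preprint}.

\bibitem{KN}
J.~Kranz and S.~Nishikawa, Bernoulli shifts on additive categories and algebraic $K$-theory of wreath products, \emph{Preprint}, 2024.

\bibitem{Lueck}
W.~L\"uck, \emph{Isomorphism Conjectures in $K$- and $L$-Theory}, Springer, 2025.

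\bibitem{HTT}
J.~Lurie, \emph{Higher Topos Theory}, Annals of Mathematics Studies 170, 2009.

\bibitem{HA}
J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Nee}
A.~Neeman, The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{25} (1992), 547--566.

\bibitem{Wang}
K.~Wang, On passage to over-groups of finite indices of the Farrell-Jones conjecture, arXiv:1512.01704.

\end{thebibliography}
\end{document}
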